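\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,centering,body={15.27cm,22.50cm}]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tX}{\tilde X}

\title{Peakon resolution for a nonisospectral Camassa-Holm equation in an inhomogeneous medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Starting from a question of Chang, Chen and Hu (Adv. Math. 263 (2014) 154--177), we study a Camassa-Holm equation whose coefficient depends on position. It has multipeakon solutions, but their collisions are inelastic and the spectrum is not conserved. We prove that every conservative solution of finite energy splits, in each region $|x|>\delta t$, into peakons and antipeakons of constant amplitudes. The medium may be periodic or random, and need not be close to a homogeneous one. The region is optimal: an arbitrarily small inhomogeneity can turn all the energy of a positive solution into radiation.
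\end{abstract}
\begin{quote}
\noindent {\bfseries Keywords:}
Nonisospectral Camassa-Holm equation; Multipeakon solutions; Soliton resolution; Inhomogeneous medium
\end{quote}

\section{Introduction}
The Camassa-Holm equation \cite{CH}, which we normalize as
\begin{equation}\label{CH}
m_t+(um)_x+mu_x=0,\qquad 2m=u-u_{xx},
\end{equation}
is best known for its multipeakon solutions
\begin{equation}\label{peakons}
u(x,t)=\sum_{j=1}^N m_j(t)e^{-|x-x_j(t)|}.
\end{equation}
Beals, Sattinger and Szmigielski \cite{BSS} expressed them by Hankel determinants. Their importance comes from the expectation, stated as a conjecture by McKean \cite{McK}, that a general solution eventually splits into peakons. For integrable momentum this was proved by Eckhardt and Teschl \cite{ET}, by means of the conserved spectrum.

Chang, Chen and Hu \cite{CCH} showed that multipeakons can survive when the spectrum moves. They also considered coefficients depending on $t$, and asked for further nonisospectral Camassa-Holm equations with multipeakon solutions. Behind this question lies a second one. If the spectrum is no longer conserved, do the peakons still describe the general solution?

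We address both questions for the variable coefficient Camassa-Holm (VCH) equation
\begin{equation}\label{VCH}
m_t+(c(x)um)_x+c(x)mu_x=0,\qquad 2m=u-u_{xx}.
\end{equation}
Throughout the paper we assume
\begin{equation}\label{H}
c\in C^2(\RR),\quad 0<c_0\le c\le c_1,\quad \sup|c''|<\infty,\quad |c'|\le\theta c\ \text{ for some }\theta<1.
\end{equation}
The last condition says that the medium varies more slowly than the tail of a peakon. Nothing is assumed about limits of $c$ at infinity or about the size of $c_1/c_0$. In the travel time coordinate
\[
\tau(x)=\int_0^x\frac{ds}{c(s)},
\]
\eqref{VCH} is the geodesic equation of the right-invariant metric $\int(cu^2+u_\tau^2/c)\,d\tau$. It admits the solutions \eqref{peakons} for every $c$. It is nonisospectral in the sense that the Camassa-Holm spectrum changes in time unless $c$ is constant; no Lax pair is claimed.

Our main result, Theorem \ref{main}, states that for \emph{every} $u_0\in H^1(\RR)$ and every $\delta>0$ the conservative solution satisfies
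\[
\Big\|u(\cdot,t)-\sum_{|a_j|\ge\delta}a_je^{-|\cdot-x_j(t)|}\Big\|_{H^1(|\tau(x)|>\delta t)}\longrightarrow0\qquad(t\to\infty),
\]
with constant amplitudes $a_j$ and separating peaks. There is no condition on the size, sign or decay of the data, and wave breaking is allowed. Theorem \ref{dissolve} shows that $\delta t$ cannot be replaced by any function $o(t)$, even if $c$ is arbitrarily close to $1$.

The earlier rigorous work known to us on long waves in variable media follows a soliton through a slowly varying medium; see \cite{DS,Hol,Mun} for equations of KdV type. Asymptotic peakon-like solutions of a different variable coefficient Camassa-Holm equation are constructed on finite time intervals in \cite{SS}. We know of no previous resolution theorem for large data in a periodic or random medium.

The proof uses neither spectral theory nor a Liouville theorem. We split the energy into two densities and follow the plane curve traced out by their primitives. A peak is a corner of this curve. The main point is that a weighted area between the curve and the corner is almost nonincreasing in time, provided that one density is multiplied by $c^{-2}$. The peakons can then be extracted one after another.

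Section 2 recalls the constant coefficient theory. Section 3 constructs the solutions and collects the identities we need. The resolution theorem is proved in Section 4. Special media and special data are treated in Section 5, and Section 6 lists some open points.

\section{Review of the constant coefficient case}
Equation \eqref{CH} preserves the spectrum of
\begin{equation}\label{spec}
f_{xx}=(\tfrac14+zm)f.
\end{equation}
By \cite{BSS}, a multipeakon separates as $t\to\pm\infty$ into free peakons whose amplitudes are the numbers $-1/z$, with $z$ running over the eigenvalues. We shall use only the classical case of two positive peakons \cite{CH,BSS}. Let $x_1>x_2$ and
\[
I=m_1m_2(1-e^{x_2-x_1}).
\]
Then $m_1+m_2$ and $I$ are conserved, and the asymptotic amplitudes $a>b$ are given by $a+b=m_1+m_2$ and $ab=I$. The larger peakon is behind as $t\to-\infty$ and ahead as $t\to+\infty$, and the convergence to free motion is exponential.

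Resolution was obtained in \cite{Li} for a class of infinite sums of peakons and in \cite{ET} for finite signed measures $m$; see \cite{Eck} for conservative solutions with decaying data. All these proofs rest on isospectrality. The other approach is through conservation laws. Constantin and Strauss \cite{CS} proved orbital stability of a peakon from the energy and the cubic invariant $\int u(u^2+u_x^2)dx$. Molinet \cite{Mol} proved asymptotic stability for $m\ge0$, following the scheme of Martel and Merle \cite{MM}. Recently Chen and Qiao \cite{CQ} proved orbital stability for the $b$-family with $m\ge0$, using the conserved momentum $\int m\,dx$ and one-sided moments.

\textbf{Remark:} For \eqref{VCH} the energy is still conserved. Translation invariance is lost, and Lemma \ref{twobody} below shows that the spectrum, the momentum and the cubic invariant can all change in a single collision.

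\section{Conservative solutions and energy identities}
As in \cite{CS}, we work with
\[
\ell=\tfrac12(u-u_x),\qquad r=\tfrac12(u+u_x),
\]
so that $r^2-\ell^2=uu_x$ and $2(\ell^2+r^2)=u^2+u_x^2$. Put
\[
A(x)=\int_{-\infty}^xe^{s-x}(c-c')\ell^2\,ds,\qquad B(x)=\int_x^\infty e^{x-s}(c+c')r^2\,ds.
\]
By \eqref{H}, $(1-\theta)c_0\le c\pm c'\le2c_1$. Applying $1-\partial_x^2$, one checks that \eqref{VCH} is equivalent to
\begin{equation}\label{weak}
u_t+cuu_x=A-B.
\end{equation}

\subsection{Conservative solutions}
We adapt the Lagrangian construction of \cite{BC,HR}. For a label $\xi\in\RR$, let $y$ be the position of the particle, $U=u(y)$, $q^2=y_\xi$, $\lambda=q\ell(y)$ and $\rho=qr(y)$. Equation \eqref{weak} becomes
\begin{equation}\label{lag}
\begin{gathered}
y_t=cU,\qquad U_t=A-B,\qquad q_t=\tfrac12c'Uq+\tfrac12c(\rho-\lambda),\\
\lambda_t=\tfrac12(c'-c)U\lambda+Aq,\qquad \rho_t=\tfrac12(c'+c)U\rho-Bq.
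\end{gathered}
\end{equation}
Here $c,c'$ are evaluated at $y$, and in $A,B$ the measures $\ell^2ds$, $r^2ds$ are replaced by $\lambda^2d\xi$, $\rho^2d\xi$. Initially $y=\xi$ and $q=1$.

\begin{lemma}\label{exist}
Let $u_0\in H^1(\RR)$ and $E=\frac14\|u_0\|_{H^1}^2$. System \eqref{lag} has a unique global solution, and
\begin{gather}
y_\xi=q^2,\qquad U_\xi=q(\rho-\lambda),\qquad qU=\lambda+\rho,\label{constr}\\
(\lambda^2)_t=-(UA)_\xi,\qquad(\rho^2)_t=-(UB)_\xi.\label{cons}
\end{gather}
The formula $u(y(\xi,t),t)=U(\xi,t)$ defines a continuous weak solution of \eqref{weak}. It satisfies $\|u(t)\|_{H^1}^2\le4E$, with equality for almost every $t$. The map $u_0\mapsto u$ is continuous from $H^1$ to $C([0,T];L^\infty)$.
\end{lemma}
We call $u$ the \emph{conservative solution}.

\begin{proof}
Let $\mathcal W$ be the Banach algebra of bounded, locally absolutely continuous functions with $\sup_k\int_k^{k+1}|f'|<\infty$. We solve \eqref{lag} for
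\[
y-\xi\in\mathcal W,\qquad U\in\mathcal W\cap L^2,\qquad q-1,\ \lambda,\ \rho\in L^2.
\]
The kernels of $A$ and $B$ are $e^{-|\xi-\xi'|}$ times bounded factors, and
\[
A_\xi=-y_\xi A+(c-c')\lambda^2,\qquad B_\xi=y_\xi B-(c+c')\rho^2.
\]
Hence $A,B\in\mathcal W\cap L^2$, and the right side of \eqref{lag} is Lipschitz on bounded sets. This gives local existence, uniqueness and continuous dependence.

Let $e_1,e_2,e_3$ be the differences between the two sides of the three relations \eqref{constr}. Then $\partial_te_3=\frac12c'Ue_3$, so $e_3=0$. Next, $\partial_te_1=c'Ue_1+ce_2$ and $\partial_te_2=-(A+B)e_1$, so $e_1=e_2=0$. Now \eqref{cons} follows by differentiation. Thus $\int\lambda^2=\int\rho^2=E$. Since $UU_\xi=\rho^2-\lambda^2$, we get $U^2\le2E$, and also $0\le A,B\le2c_1E$. Therefore $\|y-\xi\|_\infty$ grows at most linearly, the other norms are controlled by Gronwall's inequality, and the solution is global.

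By \eqref{constr}, $U$ is constant on any interval where $y$ is, and $u(t)\in H^1$, with $\lambda=q\ell(y)$ and $\rho=qr(y)$ almost everywhere on $\{q\ne0\}$. The change of variables $x=y(\xi,t)$ gives \eqref{weak} and the energy inequality. For almost every $\xi$ the vector $(q,\lambda,\rho)$ solves a linear equation in $t$ and never vanishes. At a zero of $q$ we thus have $q_t=c\rho\ne0$, so these zeros are isolated. By Fubini's theorem, for almost every $t$ we have $q\neq0$ almost everywhere, and then equality holds.
\end{proof}

\subsection{Multipeakon solutions}
Substituting \eqref{peakons} into \eqref{VCH} gives
\begin{equation}\label{ode}
\dot x_j=c(x_j)u(x_j),\qquad \dot m_j=c(x_j)m_j\sum_k\operatorname{sgn}(x_j-x_k)m_ke^{-|x_j-x_k|}.
\end{equation}
We number the peaks from the right: $x_1>\dots>x_N$. A single peakon keeps its amplitude $a$ and moves according to $\tau(x_1)=at+\text{const}$.

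\begin{lemma}\label{multi}
As long as the peaks remain distinct, \eqref{peakons} and \eqref{ode} give the conservative solution. If all $m_j(0)>0$, this holds for all time. For $N=2$,
\begin{equation}\label{Idot}
\dot I=(m_1+m_2)\,\frac{c(x_1)-c(x_2)}{e^{x_1-x_2}-1}\,I.
\end{equation}
\end{lemma}
\begin{proof}
The function $e^x\ell=\sum_{x_j<x}m_je^{x_j}$ is a step function. By \eqref{ode}, the time derivative of $m_je^{x_j}$ is $c(x_j)e^{-x_j}$ times the jump of $(e^x\ell)^2$ at $x_j$. Summation by parts gives $\ell_t=A+c\ell^2$ between the peaks, and similarly $r_t=-B-cr^2$. There $\ell_x=-\ell$ and $r_x=r$, so
\[
\ell_t+cu\ell_x=A-c\ell r,\qquad r_t+cur_x=c\ell r-B.
\]
The peaks are trajectories of the Lipschitz field $cu$, and along its other trajectories these equations give \eqref{lag}.

Positive amplitudes stay positive, and the energy bounds them. Then $|u_x|\le u$, so the gaps cannot close in finite time. Formula \eqref{Idot} follows by differentiating $I$.
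\end{proof}
Since $1/I$ is the product of the two eigenvalues of \eqref{spec}, the flow is isospectral only for constant $c$.

\subsection{Energy identities}
Define the nonincreasing functions
\[
L(x,t)=\int_x^\infty\ell^2ds,\qquad R(x,t)=\int_x^\infty r^2ds,
\]
which take values in $[0,E]$. At the exceptional times of Lemma \ref{exist}, one point may carry an interval of labels. We therefore always read $\ell^2dx$, $r^2dx$, $dx$ as $\lambda^2d\xi$, $\rho^2d\xi$, $q^2d\xi$. Then $L$ and $R$ are continuous in $(\xi,t)$. Unless a label is specified, a statement about them at a point $x$ is meant for every label at $x$. The words \emph{ahead} and \emph{behind} refer to larger and smaller labels, and $D$ is the time derivative at a fixed label.

\begin{lemma}\label{tail}
We have $L-R=\frac12u^2$, and for $x\le s$,
\begin{align}
|u(s)-e^{x-s}u(x)|^2&\le2(R(x)-R(s)),\label{tailR}\\
|u(x)-e^{x-s}u(s)|^2&\le2(L(x)-L(s)).\label{tailL}
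\end{align}
\end{lemma}
\begin{proof}
Integrate $uu_x=r^2-\ell^2$, $(e^xu)_x=2e^xr$ and $(e^{-x}u)_x=-2e^{-x}\ell$, and apply the Cauchy-Schwarz inequality.
\end{proof}

\begin{lemma}\label{ident}
We have $DL=uA$. If $w(x,t)$ is $C^1$, bounded and Lipschitz, then
\begin{equation}\label{weight}
D\int_x^\infty wr^2ds=wuB+\int_x^\infty\big[(w_t+cuw_x)r^2+w_xuB\big]ds.
\end{equation}
For $x=-\infty$ this holds for almost every $t$ if $w$ is only bounded and Lipschitz. If $\sigma\in C_c^1((0,E))$, then
\begin{equation}\label{mean}
\frac{d}{dt}\int\tau\,\sigma(R)r^2dx=\int\sigma(R)\,u\,\Big(r^2+\frac Bc\Big)dx.
\end{equation}
\end{lemma}
\begin{proof}
Use \eqref{cons} and integrate by parts in $\xi$. Lipschitz weights are handled by mollification, since $r^2dx$ is absolutely continuous for almost every $t$. For \eqref{mean}, note that $D\tau=u$ and $(\sigma(R)\rho^2)_t=-(\sigma(R)UB)_\xi$.
\end{proof}

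\section{Peakon resolution for the VCH equation \eqref{VCH}}
\begin{theorem}\label{main}
Assume \eqref{H}, and let $u$ be the conservative solution with data $u_0\in H^1(\RR)$. There are a finite or countable, possibly empty, family of real numbers $a_j\ne0$ with $2\sum a_j^2\le\|u_0\|_{H^1}^2$, and functions $x_j(t)$, such that as $t\to\infty$
\[
\frac{\tau(x_j(t))}t\to a_j,\qquad|x_j(t)-x_k(t)|\to\infty\quad(j\ne k),
\]
and for every $\delta>0$
\[
\Big\|u(\cdot,t)-\sum_{|a_j|\ge\delta}a_je^{-|\cdot-x_j(t)|}\Big\|_{H^1(|\tau(x)|>\delta t)}\to0.
\]
\end{theorem}

The proof is an induction on the energy, counted from the right. We may assume $E>0$. A level $\nu\in(0,E]$ is called \emph{resolved} if there is a $C^1$ path $Y(t)$ with $\liminf_{t\to\infty}\dot Y>0$ such that
\begin{itemize}
\item[(R1)] $\int^\infty A(Y(t),t)\,dt<\infty$;
\item[(R2)] $\limsup_{t\to\infty}L(Y(t)-z,t)\le\nu$ for every $z$;
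\item[(R3)] $\lim_{z\to\infty}\liminf_{t\to\infty}R(Y(t)-z,t)\ge\nu$.
\end{itemize}
Thus $Y$ follows the last peakon found so far. The level $\nu=0$ is also called resolved. In that case $Y=+\infty$, and all terms below that involve $Y$ are omitted.

Let $\nu$ be resolved and $\nu+3\eta<E$. Choose $\sigma\in C_c^1((\nu+2\eta,\nu+3\eta))$ with $0\le\sigma\le2/\eta$ and $\int\sigma=1$, and define $X=X_\eta(t)$ by
\[
\tau(X)=\int\tau\,\sigma(R)r^2dx.
\]
By \eqref{mean}, $X$ is $C^1$ with bounded speed. Since $\sigma(R)r^2dx$ is a probability measure, $X$ carries a label in the interval
\[
J=\{\nu+2\eta\le R\le\nu+3\eta\}.
\]
We identify $X$ with that label. By (R2) and $R\le L$, we have $Y-\max J\to\infty$.

\begin{lemma}\label{speed}
For all large $t$, $\ \int\sigma(R)B/c\,dx\le C_0\min\{1,|J|\}$, where $C_0=20c_1/c_0$ and $|J|$ is the length of $J$ in $x$.
\end{lemma}
\begin{proof}
By (R3), fix $z$ with $R(Y-z)\ge\nu-\eta$ for large $t$. Splitting the integral that defines $B$ at $Y-z$, we get
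\[
\int_JB\,dx\le2c_1\min\{1,|J|\}\big(4\eta+Ee^{\max J-Y+z}\big).
\]
The last term tends to zero.
\end{proof}

The next lemma is the heart of the proof. It says that a peak which appears at a resolved level at one late time stays there forever.

\begin{lemma}\label{persist}
Let $\nu$ be resolved, $a>0$ and $\nu'=\nu+a^2/2$. For every sufficiently small $\eta>0$ and every $\gamma\in(0,\eta/2]$ there are $\eps>0$ and $T\ge0$ with the following property. Suppose that at some time $t_0\ge T$ a label $\xi_0$ satisfies
\[
|R-\nu|\le\eps,\qquad u\ge a-\eps.
\]
Then $\int_{t_0}^\infty A(X_\eta(t),t)\,dt<\infty$, and for all $t\ge t_0$:
\begin{itemize}
\item[(i)] $u>a/2$ wherever $\nu+\eta\le R\le\nu+3\eta$;
\item[(ii)] $L\ge\nu'-\gamma$ wherever $R\ge\nu+\gamma$.
\end{itemize}
If $\nu=0$, one can take $T=0$, and the choices of $\eta$ and $\eps$ depend on the solution only through an upper bound for $E$.
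\end{lemma}

\begin{proof}
Fix $0<v\le c_0a/2$ with $v<\liminf\dot Y$, and put $\delta_0=\min\{a/4,\,v/(10c_1)\}$. Fix $z_0\ge2$ with $\sqrt{2E}\,e^{1-z_0}\le\delta_0/2$, and put $u_*=\frac a4e^{-z_0-1}$. We require
\[
\sqrt{8\eta}\le\min\{u_*,\delta_0/2\};
\]
one more condition on $\eta$ appears in Step 3. The positive constants $C,\kappa$ below may depend on these choices and on $\eta$, but not on $\gamma$, $\eps$ or $t$.

For small $\eps\le\eta/2$, the label $\xi_0$ has $L\ge\nu'-C\eps\ge\nu'-\eta/2$ at time $t_0$. In particular $\nu+3\eta<E$, so $X=X_\eta$ is defined. Put
\[
d=Y-X,\qquad\tX=X+\tfrac23d.
\]
Since $d\to\infty$, we can choose $T$ such that for $t\ge T$
\begin{equation}\label{T}
\dot Y\ge v,\qquad\tX\ge X+z_0+2,\qquad R(\tX)\ge\nu-\eps,\qquad\int_T^\infty A(Y)\,dt\le\eps.
\end{equation}

At time $t_0$, every label behind $\xi_0$ with $R\le\nu+3\eta$ has $u^2=2(L-R)\ge a^2-8\eta>a^2/4$. By continuity in the label, (i) holds at $t_0$. Property (i) is open in $t$. Let $[t_0,t_1)$ be the maximal interval on which it holds. Steps 1--4 take place on this interval.

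\medskip
\noindent\emph{Step 1: the shape of $u$ ahead of $X$.}
By \eqref{mean} and (i), $\dot X\ge v$. By \eqref{tailR},
\begin{equation}\label{shape}
|u(x)-e^{X-x}u(X)|\le\sqrt{8\eta}\quad\text{at all labels ahead of $X$ with }R\ge\nu-\eta.
\end{equation}
Consequently
\begin{equation}\label{shape2}
u\ge u_*\ \text{ on }[X,X+z_0+1],\qquad|u|\le\delta_0\ \text{ on }[X+z_0-1,\tX].
\end{equation}
Together with (i), this shows that $R<\nu+\eta$ on $[X+z_0-1,\infty)$. Moreover
\[
\int_X^{X+z_0}\ell^2dx\ge\tfrac12\big(u(X)^2-u(X+z_0)^2\big)\ge\tfrac3{32}a^2,
\]
and hence
\begin{equation}\label{ed}
e^{-d}\le CA(Y).
\end{equation}

\noindent\emph{Step 2: the incoming energy is small.}
We use a moving weight in the spirit of \cite{MM,EM}. Since $d$ may grow very slowly, the weight has to be tied to both paths. Let
\[
\psi=1-\min\Big\{1,\ \big(e^{-(x-X-z_0)/2}-e^{-(\tX-X-z_0)/2}\big)_+\Big\}.
\]
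Then $\psi$ increases from $0$ to $1$ on an interval $(x_0,\tX)$ with $X+z_0-1\le x_0\le X+z_0$, and there $\psi_x=\frac12e^{-(x-X-z_0)/2}$. Both $X$ and $\tX$ have speed at least $v$, so $\psi_t\le-v\psi_x$. Put
\[
V=\int\psi r^2dx=\int\psi_xR\,dx,\qquad P=\int\psi_xr^2dx,\qquad\Phi=\int_{X+z_0+1}^\infty e^{X-x}r^2dx.
\]
For $x<\tX$ we have $B(x)\le2c_1\int_x^{\tX}e^{x-s}r^2ds+e^{x-\tX}B(\tX)$. Thus \eqref{weight} and \eqref{shape2} give
\[
\dot V\le-(v-5c_1\delta_0)P+B(\tX)\int\psi_xe^{x-\tX}|u|\,dx.
\]
Insert $u(x)=e^{x_0-x}u(x_0)+2\int_{x_0}^xe^{s-x}r\,ds$. The last integral is then at most
\[
Ce^{-2d/3}+4\int\psi_xe^{x-\tX}|r|\,dx\le C\big(e^{-2d/3}+e^{-d/6}P^{1/2}\big).
\]
Also $\Phi\le CP+Ce^{-2d/3}B(\tX)$. Therefore
\begin{equation}\label{V1}
\dot V\le-\kappa\Phi+C\big(e^{-2d/3}B(\tX)+e^{-d/3}B(\tX)^2\big).
\end{equation}
To estimate $B(\tX)$, integrate $e^{-x}u_x^2=4e^{-x}\ell^2+(e^{-x}u^2)_x$ over $(\tX,Y)$ and use $r=\ell+u_x$. This gives
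\[
B(\tX)\le C\Big(e^{-d/3}+\int_{\tX}^Y\ell^2dx\Big),\quad\text{where}\quad\int_{\tX}^Y\ell^2dx\le\min\{E,\,Ce^{d/3}A(Y)\}.
\]
By \eqref{ed}, inequality \eqref{V1} becomes $\dot V\le-\kappa\Phi+CA(Y)$.

By \eqref{T}, $R\ge\nu-\eps$ on the support of $\psi_x$, so $V\ge\nu-\eps$. By \eqref{shape}, at time $t_0$ the label $\xi_0$ lies behind $X+z_0-1$, so $V(t_0)\le\nu+\eps$. Integration in time gives $V\le\nu+C\eps$ and a bound on $\int\Phi\,dt$. Since $\psi(X+z_0+1)\ge1-e^{-1/2}$, we conclude that
\begin{equation}\label{flux}
\int_{t_0}^{t_1}\Phi\,dt\le C\eps,\qquad R(X+z_0+1)\le\nu+C\eps.
\end{equation}

\noindent\emph{Step 3: the area functional.}
Let $0\le\chi\le1$ be smooth, equal to $1$ on $(-\infty,z_0+1]$ and to $0$ on $[z_0+2,\infty)$. Put
\[
w=\frac{\chi(x-X)}{c(x)^2},\qquad S(x)=\int_x^\infty wr^2ds.
\]
By \eqref{weight} and the definitions of $A$ and $B$,
\[
DS(x)=\int_x^\infty k(x,s)r(s)^2ds,\qquad(wuA)(s)=\int_{-\infty}^sk_0(x,s)\ell(x)^2dx,
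\]
where
\begin{align*}
k(x,s)&=(w_t+cuw_x)(s)+(c+c')(s)\Big[e^{x-s}(wu)(x)+\int_x^se^{z-s}(w_xu)(z)\,dz\Big],\\
k_0(x,s)&=e^{x-s}(c-c')(x)\,(wu)(s).
\end{align*}
On $[X,X+z_0+1]$ we have $w=c^{-2}$, and the two kernels agree on the diagonal:
\[
k(s,s)=\frac{-2c'u+(c+c')u}{c^2}=k_0(s,s).
\]
This is the reason for the factor $c^{-2}$.

Let $X\le x\le s\le X+z_0+1$. Then $k_0$ is bounded below by a positive constant, and $|k-k_0|$ is bounded by a constant times $s-x+|u(s)-u(x)|$. Since $u\ge u_*$ here,
\[
s-x\le\frac2{u_*^2}\int_x^s(\ell^2+r^2),\qquad|u(s)-u(x)|\le\frac1{u_*}\int_x^s(\ell^2+r^2).
\]
Hence there is a constant $K>0$, \emph{independent of $\eta$}, such that
\begin{equation}\label{kk}
k(x,s)\le k_0(x,s)\,e^{K(L(x)-L(s))+K(S(x)-S(s))}.
\end{equation}
Put $\eta_1=\eta/c_1^2$. Our last condition on $\eta$ is $2/\eta_1\ge K$. For $L_*=\nu'$ or $L_*=E+1$, define
\[
\varphi(S)=(\eta_1-S)_+^2,\qquad h(L)=(L_*-L)_+e^{-KL},\qquad G(L)=\int_L^\infty h,
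\]
\[
\omega=h(L)\varphi(S),\qquad\mathcal N(t)=\int G(L)\varphi(S)\,wr^2dx.
\]
The functions $e^{KS}\varphi(S)$ and $e^{KL}h(L)$ are nonincreasing on $[0,\infty)$. By Step 1, $S\ge\eta_1$ behind $X$, so $\varphi(S)$ and $\omega$ vanish there.

In the label variable, $(\varphi(S)w\rho^2)_t=-(\varphi(S)DS)_\xi$. Integrating by parts and using $DL=uA$, we obtain
\begin{align*}
\dot{\mathcal N}&=\int\omega\,\big(\ell^2DS-wuA\,r^2\big)dx\\
&=\iint_{x<s}\big[\omega(x)k(x,s)-\omega(s)k_0(x,s)\big]\ell(x)^2r(s)^2\,dx\,ds.
\end{align*}
We divide the pairs $(x,s)$ into three classes.
\begin{itemize}
\item If $s>X+z_0+1$, then $|k|+|k_0|\le Ce^{X-s}$. These pairs contribute at most $C\Phi$.
\item If $X<x<s<X+z_0+1$, the bracket is nonpositive by \eqref{kk}.
\item If $x<X$ and $s<X+z_0+1$, then $\omega(x)=0$, and only $s>X$ contributes. Integration in $x$ produces the factor $A(X)$.
\end{itemize}
Thus, for almost every $t$,
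\begin{equation}\label{Ndot}
\dot{\mathcal N}\le C\Phi-\kappa A(X)\int_X^{X+z_0+1}\omega\,wr^2dx.
\end{equation}

\noindent\emph{Step 4: proof of (ii).}
Take $L_*=\nu'$. At time $t_0$ we have $G(L)\le C\eps$ behind $\xi_0$, and $S(\xi_0)\le C\eps$ by \eqref{T}. So $\mathcal N(t_0)\le C\eps$. By \eqref{flux} and \eqref{Ndot}, $\mathcal N\le C\eps$ on $[t_0,t_1)$.

Consider a label with $R\ge\nu+\gamma$. For small $\eps$, \eqref{flux} gives $S\ge\gamma/(2c_1^2)$ there. If it had $L<\nu'-\gamma$, the same would hold at all labels ahead of it, and then
\[
\mathcal N\ge G(\nu'-\gamma)\int_0^{\gamma/(2c_1^2)}\varphi(S)\,dS.
\]
The right side is positive and independent of $\eps$. For small $\eps$ this is impossible, which proves (ii) on $[t_0,t_1)$.

\medskip
\noindent\emph{Step 5: conclusion.}
Suppose $t_1<\infty$. By (ii) and continuity, at time $t_1$ we have $u^2\ge a^2-8\eta$ on the interval $\{\nu+\eta\le R\le\nu+3\eta\}$. By (i) and continuity, $u\ge a/2$ at its labels with $R=\nu+2\eta$. So (i) holds at $t_1$, contrary to maximality. Hence $t_1=\infty$.

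Finally take $L_*=E+1$. Then $h(L)\ge e^{-KE}$, and
\[
\int_X^{X+z_0+1}\varphi(S)wr^2dx\ge\tfrac13\eta_1^3-C\Phi.
\]
Since $A$ is bounded, \eqref{Ndot} gives $\dot{\mathcal N}\le C\Phi-\kappa A(X)$. As $\mathcal N\ge0$, the function $A(X)$ is integrable in time.
\end{proof}

For a resolved level $\nu$, the candidate for the next amplitude is
\[
a(\nu)=\lim_{\eta\to0}\ \limsup_{t\to\infty}\ \sup\{u:\ |R-\nu|\le\eta\}.
\]

\begin{lemma}\label{stop}
If $a(\nu)\le0$, then $\limsup_{t\to\infty}R(\tau^{-1}(\delta t),t)\le\nu$ for every $\delta>0$.
\end{lemma}
\begin{proof}
We may assume $\nu<E$. By \eqref{mean} and Lemma \ref{speed}, for small $\eta$ and large $t$,
\[
\frac d{dt}\tau(X_\eta)\le(1+C_0)\max\{0,\sup\nolimits_Ju\}\le\delta/2.
\]
Ahead of $X_\eta$ we have $R\le\nu+3\eta$. Let $\eta\to0$.
\end{proof}

\begin{lemma}\label{next}
If $a=a(\nu)>0$, then $\nu'=\nu+a^2/2$ is resolved, with the path $X_\eta$ for any small $\eta$. There is a point $x_*(t)=X_\eta(t)+O(1)$ such that
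\[
u(x_*(t),t)\to a,\qquad\tau(x_*(t))/t\to a.
\]
\end{lemma}
\begin{proof}
The hypothesis of Lemma \ref{persist} holds with arbitrarily small $\eps$ at arbitrarily late times. So for each small $\eta$ and $\gamma$, the statements (i), (ii) and \eqref{shape} hold for large $t$. In particular $\nu'\le E$. The path $X=X_\eta$ has speed at least $v$ and satisfies (R1).

We prove (R2) for $X$ and $\nu'$. Let $\beta>0$. By the definition of $a$ and by (i), for small $\eta'\le\eta/2$ the path $X'=X_{\eta'}$ satisfies $L(X')\le\nu'+\beta$ for large $t$. By \eqref{shape}, $X\le X'\le X+z_0$. Suppose that at times $t_k\to\infty$ some label at $X-z$ has $L\ge\nu'+3\beta$. The derivative $DL=uA$ and all speeds are bounded. So on a time interval of fixed length after $t_k$, this label has $L\ge\nu'+2\beta$ and stays within a bounded distance behind $X'$. On these intervals $A(X')$ is bounded below by a positive constant. This contradicts its integrability, and (R2) follows.

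Let $x_*(t)$ be the position of a label with $L+R=\nu+\nu'$. By (ii), this label is ahead of $X$ and has $R\le\nu+o(1)$. By (R2), it has $L\le\nu'+o(1)$. Hence $R\to\nu$ and $L\to\nu'$ there. Since $L-R>0$ between $X$ and $x_*$, the sign of $u$ is constant on this interval, and $u(x_*)\to a$. By \eqref{shape}, $x_*\le X+z_0$.

For each $z>0$, (R2) now gives $L(x_*-z)\to\nu'$. By \eqref{tailL}, $u(x_*-z)\to ae^{-z}$, so $R(x_*-z)\to\nu'-\frac12a^2e^{-2z}$. This proves (R3).

It remains to find the speed. By (i), $|J|$ is bounded. By (ii) and (R2), $L\to\nu'$ uniformly on $J$. Therefore $u=a+O(\eta)+o(1)$ on $J$, and
\[
|J|\le8a^{-2}\int_J(\ell^2+r^2)dx\le8a^{-2}\eta+o(1).
\]
Now \eqref{mean} and Lemma \ref{speed} give $\tau(X_\eta)/t=a+O(\eta)+o(1)$. The point $x_*$ does not depend on $\eta$, and $x_*-X_\eta$ is bounded. Letting $\eta\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
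Start from $\nu_0=0$. As long as $a_n:=a(\nu_{n-1})>0$, Lemma \ref{next} gives a resolved level $\nu_n=\nu_{n-1}+a_n^2/2$ and a point $x_n(t)$ with $u(x_n)\to a_n$ and $\tau(x_n)/t\to a_n$. Since $Y-X\to\infty$, we have $x_{n-1}-x_n\to\infty$, and so $a_{n-1}\ge a_n$.

Let $E_+=\sup\nu_n$. If the process does not stop, then $a_n\to0$. In that case by (R2), and otherwise by Lemma \ref{stop},
\begin{equation}\label{Eplus}
\limsup_{t\to\infty}R(\tau^{-1}(\delta t),t)\le E_+\qquad\text{for all }\delta>0.
\end{equation}

Fix $\delta>0$. We choose an index $n$, such that every $a_j\ge\delta$ has $j\le n$, and a point $b(t)$ such that for large $t$
\[
\tau(b)\le\delta t,\qquad x_n-b\to\infty,\qquad L(b)\le\nu_n+o(1).
\]
If the process does not stop, take $n$ with $a_n<\delta$. By (R2), $b=x_n-z(t)$ works when $z(t)\to\infty$ slowly enough. If the process stops, let $n$ be the last index and $b=\tau^{-1}(\delta't)$ with $0<\delta'<\min\{\delta,a_n\}$; for $n=0$ the conditions involving $a_n$ and $x_n$ are dropped. By \eqref{Eplus} and (R3), $R\to\nu_n$ both at $\tau^{-1}(\delta't/2)$ and at $b$. Then \eqref{tailR} gives $u(b)\to0$, so $L(b)\to\nu_n$.

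Write $p_j=e^{-|\cdot-x_j|}$ and recall that $\langle f,p_j\rangle_{H^1(\RR)}=2f(x_j)$. In $H^1(b,\infty)$ we have, for $j,k\le n$,
\[
\|u\|^2\le2(L+R)(b)\le2\sum_{j\le n}a_j^2+o(1),\qquad\langle u,p_j\rangle\to2a_j,\qquad\langle p_j,p_k\rangle\to2\delta_{jk}.
\]
Expanding the square gives $\|u-\sum_{j\le n}a_jp_j\|_{H^1(b,\infty)}\to0$. The terms with $a_j<\delta$ tend to zero in $H^1(\tau>\delta t)$. This proves the assertion in the region $\tau>\delta t$.

The substitution $u(x,t)\to-u(-x,t)$, $c(x)\to c(-x)$ preserves \eqref{H} and \eqref{lag}. It yields the negative amplitudes and the region $\tau<-\delta t$. Finally, for any finite set of the peaks,
\[
0\le\Big\|u-\sum a_jp_j\Big\|^2_{H^1(\RR)}\le4E-2\sum a_j^2+o(1).\qedhere
\]
\end{proof}

\section{Special cases of the VCH equation \eqref{VCH}}

\subsection{Periodic and random media}
Let $c$ satisfy \eqref{H} and be periodic, almost periodic, or a sample of a stationary ergodic process. Then $\tau(x)/x$ tends, as $x\to\pm\infty$, to the mean $\langle1/c\rangle$ (almost surely in the last case). Theorem \ref{main} gives the following.

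\begin{corollary}
In such a medium, for all $u_0\in H^1(\RR)$ simultaneously, the peakons of Theorem \ref{main} satisfy $x_j(t)/t\to a_j/\langle1/c\rangle$.
\end{corollary}

\subsection{Data near one peakon}
\begin{corollary}
Let $a>0$ and $\beta>0$. There is $\eps>0$ such that $\|u_0-ae^{-|\cdot-x_0|}\|_{H^1}\le\eps$ for some $x_0$ implies
\[
\sup_{t\ge0}\ \inf_z\|u(\cdot,t)-ae^{-|\cdot-z|}\|_{H^1}\le\beta.
\]
Moreover, the train in Theorem \ref{main} is not empty, and its largest amplitude is within $\beta$ of $a$.
\end{corollary}
\begin{proof}
Apply Lemma \ref{persist} with $\nu=0$, $t_0=0$, $\xi_0=x_0$ and $\gamma=\eta/2$. For all $t\ge0$ we get $\dot X\ge v$ and $u(X)\ge(a^2-8\eta)^{1/2}$. The first claim follows from
\[
\|u-ae^{-|\cdot-X|}\|_{H^1}^2\le4E-4au(X)+2a^2.
\]
Since $X$ eventually lies in a region covered by Theorem \ref{main}, the largest amplitude is between $(a^2-8\eta)^{1/2}$ and $\sqrt{2E}$.
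\end{proof}

\subsection{Nonnegative momentum}
For $m\ge0$ the part of the solution left behind the peakons is uniformly small on average, so the resolution extends to the whole line in this sense.

\begin{corollary}\label{positive}
If $u_0\in H^1(\RR)$ and $u_0-u_0''\ge0$, then all $a_j$ are positive and
\[
\lim_{\delta\to0}\ \limsup_{T\to\infty}\frac1T\int_0^T\sup_{\tau(x)\le\delta t}|u(x,t)|\,dt=0.
\]
\end{corollary}
\begin{proof}
By the bipolar theorem, $u_0$ is an $H^1$ limit of positive multipeakons. So $u\ge0$ by Lemmas \ref{exist} and \ref{multi}. Let $\gamma>0$. By (R3), $R\ge E_+-\gamma$ on $\{\tau\le\delta t\}$ for small $\delta$ and large $t$. If $E-E_+\le2\gamma$, then $u^2\le6\gamma$ there.

Otherwise, take $\sigma\in C_c^1((E_+,E))$ with $\sigma\ge0$ and $\sigma=1$ on $[E_++\gamma,E-\gamma]$. By \eqref{Eplus}, $M(t)=\int\tau\sigma(R)r^2dx$ satisfies $M(t)\le o(t)$. Wherever $R\ge E_++\gamma$, \eqref{mean} gives
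\[
u^3=3\int_{-\infty}^xu(r^2-\ell^2)\,ds\le3\dot M+3\gamma\sqrt{2E}.
\]
Wherever $|R-E_+|\le\gamma$, the value of $u^2$ exceeds its value at the level $E_++\gamma$ by at most $4\gamma$. Average in time and let $\gamma\to0$.
\end{proof}

\subsection{A medium that dissolves all peakons}
For constant $c$, the cubic invariant prevents a nonzero solution with $m\ge0$ from decaying uniformly. An arbitrarily weak inhomogeneity removes this obstruction.

\begin{theorem}\label{dissolve}
Let $0<\eps\le\frac12$ and let $g(t)=o(t)$. There are a smooth $c$ with $\|c-1\|_{C^2}\le\eps$ and a datum $u_0\in H^1(\RR)$, an infinite sum of positive peakons, such that
\[
\lim_{t\to\infty}\|u(\cdot,t)\|_{L^\infty}=0,\qquad\limsup_{t\to\infty}\|u(\cdot,t)\|_{L^2(x>g(t))}>0.
\]
\end{theorem}
For this solution the train in Theorem \ref{main} is empty, and the convergence fails in the region $x>g(t)$.

Call a smooth $c\ge1$ a \emph{bump} if $c-1$ has compact support and $\|c-1\|_{C^2}\le\eps$. For a bump and bounded positive amplitudes, \eqref{ode} reads, in the variables $\tau_j=\tau(x_j)$,
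\begin{equation}\label{free}
\dot\tau_j=m_j+O(\mathcal E),\qquad\dot m_j=O(\mathcal E),\qquad\mathcal E=\sum_{j\ne k}e^{-|\tau_j-\tau_k|}.
\end{equation}
On the set of ordered configurations, the first derivatives of the error terms are also $O(\mathcal E)$. We say that a solution has \emph{final amplitudes} $a_1>\dots>a_N>0$ if $m_j\to a_j$ and $\tau_j-a_jt$ converges, both exponentially fast. A continuity argument in \eqref{free} gives the following \emph{escape property}. If at some time $m_1>\dots>m_N>0$ and all gaps are large enough in terms of these numbers, then the gaps grow linearly, the final amplitudes exist, and they are as close to these numbers as we wish.

\begin{lemma}\label{twobody}
There are $f>1$ and $\eps_0\in(0,\frac12)$ with the following property. If $0<b\le\eps_0a$ and $b\le b'\le fb$, then some bump admits a two-peakon solution with incoming amplitudes $a,b$ and final amplitudes $(a^2+b^2-b'^2)^{1/2}$ and $b'$.
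\end{lemma}
\begin{proof}
By rescaling $u$ and $t$, assume $a=1$. Take the solution of Section 2, translated so that $m_1=m_2$ and $x_1=0$ at $t=0$. Then $I=b$, so the gap $d=x_1-x_2$ is $O(b)$. Fix a smooth nondecreasing $\zeta$ with $\|\zeta\|_{C^2}\le1$, $\zeta=0$ for $x\le1$, and $\zeta=\zeta_\infty>0$ for $x\ge2$. For $s\in[0,1]$ and large $Z$, let
\[
c(x)=1+s\eps\big(\zeta(x)-\zeta(x-Z)\big).
\]
This does not affect the solution for $t\le0$.

We have $|\dot d|\le Cd$, and conservation of energy gives $(m_1+m_2)^2-2I=1+b^2$. So on $0\le t\le4$,
\[
d=O(b),\qquad m_1+m_2=1+O(b),\qquad\dot x_1=c(x_1)+O(b).
\]
Both peaks have passed $x=2$ at $t=4$. By \eqref{Idot}, $\frac d{dt}\log I=\frac d{dt}\log c(x_1)+O(b)$, and therefore
\[
I(4)=b\,(1+s\eps\zeta_\infty)(1+O(b)).
\]
From then until $x_1=Z$ the coefficient is constant. The peakons separate, and the smaller amplitude approaches $I(4)(1+O(b^2))$. For large $Z$ the escape property applies when $x_1=Z$, uniformly in $s$. So the smaller final amplitude is continuous in $s$. It equals $b$ for $s=0$. For $s=1$ it is at least $fb$ with $f=1+\eps\zeta_\infty/2$, if $\eps_0$ is small. The intermediate value theorem and conservation of energy finish the proof.
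\end{proof}

Next we let the first $n$ peakons of a train overtake one small peakon in turn.

\begin{lemma}\label{seed}
Let $u$ be a positive $N$-peakon solution for a bump $c$, with final amplitudes $a_1>\dots>a_N$, and put $a_{N+1}=0$. Let $1\le n\le N$ and $0<b_0\le\dots\le b_n$. Suppose that $b_i\le fb_{i-1}$ and $b_{i-1}\le\eps_0a_i$ for $1\le i\le n$, and that the numbers $a_i'=(a_i^2+b_{i-1}^2-b_i^2)^{1/2}$ satisfy
\[
a_1'>\dots>a_n'>b_n>a_{n+1}.
\]
For large $\Lambda$ there is a bump $\tilde c$, equal to $c$ on $\{\tau\le\Lambda\}$, such that the solution $\tilde u$ with data $u(x,0)+b_0e^{-|x-\tau^{-1}(\Lambda)|}$ has the following properties as $\Lambda\to\infty$. Its final amplitudes tend to $(a_1',\dots,a_n',b_n,a_{n+1},\dots,a_N)$, it converges to $u$ locally uniformly, and uniformly in $t\ge0$
\[
\|\tilde u(t)\|_\infty\le\max\{\|u(t)\|_\infty,\,2a_1\}+o(1).
\]
\end{lemma}
\begin{proof}
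We first construct an approximate solution. In the $(t,\tau)$ plane the old peakons have asymptotes $\tau=a_jt+O(1)$, and the new one starts on the line $\tau=\Lambda+b_0t$. For $i=1,\dots,n$ in turn, take the collision of Lemma \ref{twobody} with $(a,b,b')=(a_i,b_{i-1},b_i)$. Translate it, together with its bump, so that its incoming asymptotes are the line of slope $a_i$ and the current line of slope $b_{i-1}$. Its outgoing asymptotes have slopes $a_i'$ and $b_i$.

The collisions take place at points $\Lambda(t_i,Q_i)+O(1)$, where $0=t_0<t_1<\dots<t_n$ and $1<Q_1<\dots<Q_n$ do not depend on $\Lambda$. Inserting the $n$ bumps into $c$ at these travel times defines $\tilde c$; their supports are disjoint.

Divide $[0,2t_n\Lambda]$ at the times $\frac12(t_{i-1}+t_i)\Lambda$. On the first piece, use $u$ together with the freely moving new peakon. On the piece containing the $i$-th collision, use that two-peakon solution and let the other peakons move along their lines. Join the pieces by cutoffs on unit time intervals. By the ordering of the slopes, every interaction that has been omitted or altered is between peaks at distance at least $\kappa\Lambda$, for some $\kappa>0$. So, after decreasing $\kappa$, the resulting functions $(\bar\tau_j,\bar m_j)$ solve \eqref{free} for $\tilde c$ up to errors $O(e^{-\kappa\Lambda})$. Their interaction $\bar{\mathcal E}$ satisfies $\int\bar{\mathcal E}\,dt\le C$.

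Let $W=\sum_j\big(|\tau_j-\bar\tau_j|+\sqrt\Lambda\,|m_j-\bar m_j|\big)$ be the distance to the true solution. Then $W(0)=0$, and while $W\le1$,
\[
\dot W\le C\big(\Lambda^{-1/2}+\sqrt\Lambda\,\bar{\mathcal E}\big)W+C\sqrt\Lambda\,e^{-\kappa\Lambda}.
\]
Hence $W\le C\Lambda^{3/2}e^{C\sqrt\Lambda-\kappa\Lambda}\to0$ on $[0,2t_n\Lambda]$. At the end of this interval the escape property applies. All the claims follow, since the height of a colliding pair is at most $(a_i^2+b_{i-1}^2)^{1/2}\le2a_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dissolve}]
Suppose we have a solution with final amplitudes $a_1>\dots>a_n$. For a large integer $M$ and $k=1,\dots,M$, put
\[
b_{0,k}^2=\Big(1+\frac kM\Big)\frac{a_1^2}{M(f^2-1)},\qquad b_{i,k}^2=b_{i-1,k}^2+\frac{a_i^2}{2M}\quad(1\le i\le n).
\]
Then $b_{i,k}\le fb_{i-1,k}$, and all these numbers are less than $\eps_0a_n/2$ if $M$ is large. Apply Lemma \ref{seed} for $k=1,\dots,M$. After the $k$-th application the final amplitudes are, up to arbitrarily small errors,
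\[
a_1\sqrt{1-\tfrac k{2M}}>\dots>a_n\sqrt{1-\tfrac k{2M}}>b_{n,k}>\dots>b_{n,1}.
\]
The inequalities are strict, so the errors do not affect the next application. After $M$ steps the largest final amplitude is at most $\frac34a_1$. The squares of the added amplitudes sum to at most $2a_1^2/(f^2-1)$.

Start with $c=1$ and one peakon of amplitude $1$, and repeat this procedure forever. We obtain solutions $u^{(k)}$, each with one more peakon than the last, placed at $\tau=\Lambda_k$. Their largest final amplitudes $\alpha_k$ decrease to $0$, and the added amplitudes are square summable. Choose $\Lambda_{k+1}\ge\Lambda_k+1$ so large that the peaks of $u^{(k)}$ stay in $\{\tau<\Lambda_{k+1}\}$ for $0\le t\le k$, and that the term $o(1)$ in Lemma \ref{seed} is at most $2^{-k}$.

The media then stabilize on bounded sets to a smooth $c$ with $\|c-1\|_{C^2}\le\eps$, and the data converge in $H^1$ to some $u_0$. System \eqref{ode} involves $c$ only at the peaks, so $u^{(k)}$ solves the equation with this $c$ for $0\le t\le k$. By Lemma \ref{exist}, $u^{(k)}(t)\to u(t)$ uniformly for each $t$. Consequently, for all $k$ and $t$,
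\[
\|u(t)\|_\infty\le\max\{\|u^{(k)}(t)\|_\infty,\,2\alpha_k\}+2^{1-k}.
\]
Letting $t\to\infty$ and then $k\to\infty$ gives $\|u(t)\|_\infty\to0$.

Finally, all peaks of $u^{(k)}$ have positive asymptotic speeds, and the squares of its final amplitudes sum to at least $1$. So there are a time $T_k\ge k$ and a compact interval $I_k\subset(g(T_k),\infty)$ with $\|u^{(k)}(T_k)\|_{L^2(I_k)}\ge\frac12$. Fix these before choosing $\Lambda_{k+1}$. By the locally uniform convergence in Lemma \ref{seed}, all later $\Lambda_j$ can be taken so large that $\|u(T_k)\|_{L^2(I_k)}\ge\frac14$.
\end{proof}

\section{Conclusion and Discussions}
Every medium satisfying \eqref{H} gives a Camassa-Holm equation with multipeakon solutions, and these describe every conservative solution of finite energy in the regions $|x|>\delta t$. This part of peakon resolution therefore needs neither a conserved spectrum nor translation invariance. The statement that the peakons carry \emph{all} the energy is more fragile, and fails under arbitrarily small perturbations of the medium.

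Three questions remain open. First, the condition $\theta<1$ makes $A$ and $B$ positive, and we do not know whether a steeper medium can bind several peakons together. Second, the medium of Theorem \ref{dissolve} is built together with the solution; it would be interesting to know whether a given periodic or random medium can also dissolve peakons. Third, we have no analogue of Corollary \ref{positive} when the momentum changes sign.

\end{document}
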